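\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\FB}{(\mathrm{F}_B)}
\newcommand{\FFB}{(\mathrm{FF}_B)}
\newcommand{\FFT}{(\mathrm{FF}_B)/\mathrm{T}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\lc}{lc}

\begin{document}

\title[Quasi-cocycles and nontrivial type]{Quasi-cocycles of universal lattices and of elementary groups over PI rings on Banach spaces of nontrivial type}
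\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a Banach space of nontrivial type and let $n\geq 3$. We prove that the universal lattice $SL_n(\Z[x_1,\ldots,x_k])$ has property $\FFB$: every quasi-cocycle into an isometric representation on $B$ is bounded. Mimura obtained this modulo invariant vectors, for $n\geq 4$, and for $L^p$ spaces and spaces isomorphic to a Hilbert space. We also relax commutativity. If $R$ is a finitely generated ring with a monic polynomial identity, then $EL_n(R)$ has the fixed point property $\FB$, and it has $\FFB$ modulo invariant vectors. We deduce injectivity of the comparison map for second bounded cohomology.
\end{abstract}

\maketitle

\section{\textbf{Introduction and main results}}\label{sec:intro}

A countable group has Kazhdan's property (T) exactly when all its affine isometric actions on Hilbert spaces have fixed points. Two strengthenings of this condition concern us. Following Bader--Furman--Gelander--Monod \cite{BFGM}, one may replace the Hilbert space by a Banach space $B$; this gives \textit{property} $\FB$. Following Monod \cite{Mon}, one may allow a bounded error in the cocycle identity. A \textit{quasi-cocycle} for an isometric representation $\rho$ of $\Gamma$ on $B$ is a map $b\colon\Gamma\to B$ whose \textit{defect}
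\[
\Delta=\sup_{g,h\in\Gamma}\|b(gh)-b(g)-\rho(g)b(h)\|
\]
is finite. In the terminology of Mimura \cite{Mim11}, $\Gamma$ has \textit{property} $\FFB$ if all such maps are bounded. It has \textit{property} $\FFT$ if they become bounded after projection to $B/B^{\rho(\Gamma)}$. The main theorem of \cite{Mim11} is the following.

\begin{thm}[{\cite[Theorem 1.5]{Mim11}}]\label{thm:Mim}
Let $n\geq4$ and $k\geq0$. Let $B$ be an $L^p$ space with $1<p<\infty$, or a space isomorphic to a Hilbert space. Then $SL_n(\Z[x_1,\ldots,x_k])$ has $\FFT$.
\end{thm}

That paper raises four issues: the case $n=3$, the trivial representation, spaces which are not superreflexive, and noncommutative rings. We recall the later work closest to ours. Mimura extended Theorem~\ref{thm:Mim} to Schatten classes \cite{Mim13}. For Hilbert spaces the case $n=3$ follows from work of Ozawa \cite{Oz}; see \cite{Mim18}. Oppenheim \cite{Opp1} proved, using \cite{LMS}, that $SL_n(\Z)$ has $\FFB$ for $n\geq5$ and superreflexive $B$. In \cite{Opp2} he proved $\FB$ for superreflexive $B$ and the elementary groups $EL_n(R)$, $n\geq3$, over finitely generated commutative rings. Over noncommutative rings, property (T) is due to Ershov and Jaikin-Zapirain \cite{EJ}, and $(\mathrm F_{L^p})$ for $n\geq4$ to Mimura \cite{Mim15}. Quasi-homomorphisms of $SL_n$ over Euclidean rings, $n\geq6$, are treated in \cite{Mim10}.

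We work with the spaces of \textit{nontrivial type}, that is, those which do not contain the spaces $\ell^1_m$ uniformly. This class contains all superreflexive spaces and also some nonreflexive ones \cite{PX}. Lafforgue \cite{Laf} proved strong Banach property (T) in this class for $SL_3$ over non-Archimedean local fields, and Yao \cite{Yao} has recently done so for $SL_3(\mathbb R)$. Lafforgue's question whether his groups have $\FFB$ in this class is recorded in \cite[\S1]{Mim11}. Our result addresses all four issues above.

\begin{thm}[Main Theorem]\label{thm:main}
Let $n\geq3$, and let $B$ be a Banach space of nontrivial type.
\begin{enumerate}[{\upshape(i)}]
\item For every finitely generated PI ring $R$, the group $EL_n(R)$ has $\FFT$.
\item For every finitely generated commutative ring $R$, the group $EL_n(R)$ has $\FFB$. In particular, $SL_n(\Z[x_1,\ldots,x_k])$ has $\FFB$ for every $k\geq0$.
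\end{enumerate}
\end{thm}

Here a \textit{PI ring} is a ring which satisfies a monic polynomial identity. Examples are commutative rings, rings which are finite modules over their centers, and all subrings of matrix rings over commutative rings. A finitely generated PI ring need not be Noetherian or finite over its center.

On a nonreflexive space, bounded orbits do not guarantee a fixed point. The next statement is therefore separate from Theorem~\ref{thm:main}. It is the main step of the proof.

\begin{thm}\label{thm:F}
Let $n\geq3$, let $R$ be a finitely generated PI ring, and let $B$ be of nontrivial type. Then $EL_n(R)$ has $\FB$.
\end{thm}

Both theorems fail for $n=2$, since $SL_2(\Z)$ is virtually free. In Theorem~\ref{thm:F}, nontrivial type cannot be weakened to finite cotype: an infinite group has no fixed point in $\{\xi\in\ell^1(\Gamma):\sum\xi=1\}$. We do not decide whether Theorem~\ref{thm:main} holds in finite cotype. Nor do we remove ``$/\mathrm T$'' for noncommutative PI rings.

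The proof of Theorem~\ref{thm:F} starts from Oppenheim's method \cite{Opp1,Opp2}. One averages over boxes in root subgroups, and changes their sizes by means of estimates on Heisenberg groups. That method uses uniform convexity for these estimates, and again to pass from root subgroups to the whole group. For the estimates we adapt Lafforgue's use of the fast Fourier transform \cite{Laf}. For the passage to the whole group, we show that high powers of one averaging operator produce almost fixed points of a subgroup of finite index.

To bound a quasi-cocycle on elementary matrices, we apply Theorem~\ref{thm:F} to a ring with one more generator. We extend the bound to the whole group by iterating a conjugation argument of Mimura \cite{Mim11,Mim18} along a chain of ideals. The trivial representation is handled with Mennicke symbols.

As an application we obtain the following extension of \cite[Corollary 1.7]{Mim11}.

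\begin{cor}\label{cor:bdd}
Let $n\geq3$, let $R$ be a finitely generated PI ring, and let $\Gamma_0$ have finite index in $EL_n(R)$. Let $\rho$ be an isometric representation of $\Gamma_0$ on a space $B$ of nontrivial type. If $R$ is commutative, or if $\rho$ has no nonzero invariant vector, then the comparison map $H^2_b(\Gamma_0;B,\rho)\to H^2(\Gamma_0;B,\rho)$ is injective.
\end{cor}

\textit{Organization of this paper}: Section~\ref{sec:pre} collects known facts. Section~\ref{sec:heis} contains the Banach space estimates, and Section~\ref{sec:F} proves Theorem~\ref{thm:F}. The two parts of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:FF} and \ref{sec:triv}. Section~\ref{sec:app} proves Corollary~\ref{cor:bdd}.

\medskip
\noindent\textit{\textbf{Notation and convention.}}
Groups are discrete, and rings are associative and unital. We put $[g,h]=ghg^{-1}h^{-1}$. Finite sets carry the uniform probability measure, and $\E$ denotes an average. Products in $\ell^1(\Gamma)$ are convolutions. We extend an isometric representation $\rho$ linearly to $\ell^1(\Gamma)$, and an affine action $\alpha$ to finitely supported probability measures. A measure $\mu$ is \textit{$\varepsilon$-invariant under} $g$ if $\|g\mu-\mu\|_1\leq\varepsilon$.

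\section{\textbf{Preliminaries}}\label{sec:pre}

\subsection{\textbf{Type and fixed points}}
A space $B$ has nontrivial type if there are $p>1$ and $K$ such that
\[
\E_{\varepsilon\in\{\pm1\}^t}\Big\|\sum_{l=1}^t\varepsilon_l\xi_l\Big\|\leq K\Big(\sum_{l=1}^t\|\xi_l\|^p\Big)^{1/p}\qquad(t\geq1,\ \xi_l\in B).
\]
This inequality passes to quotients and ultraproducts. Nontrivial type also passes to finite direct sums and to the complexification.

\begin{lem}\label{lem:soft}
Let $\Gamma$ be generated by a finite set $S$.
\begin{enumerate}[{\upshape(i)}]
\item Suppose that $\inf_\xi\max_{s\in S}\|\alpha(s)\xi-\xi\|=0$ for every affine isometric action $\alpha$ on every space of nontrivial type. Then $\Gamma$ has $\FB$ for all such spaces.
\item Suppose that $\Gamma$ has $\FB$, and that $\rho$ is an isometric representation on $B$ with $B^{\rho(\Gamma)}=0$. Then $\|\xi\|\leq C\max_{s\in S}\|\rho(s)\xi-\xi\|$ for some $C$ and all $\xi\in B$.
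\end{enumerate}
\end{lem}

Part (i) is Gromov's scaling limit argument \cite[Corollary 5.3]{Mim11}, applied to the class of spaces with given $p$ and $K$. Part (ii) is the open mapping theorem for the coboundary map.

\subsection{\textbf{PI rings}}\label{subsec:PI}
A ring is PI if and only if it satisfies a multilinear identity $y_1\cdots y_l=\sum_{\sigma\neq1}n_\sigma y_{\sigma(1)}\cdots y_{\sigma(l)}$ with $n_\sigma\in\Z$. Such an identity passes to subrings, quotients, direct powers and central localizations. We use three classical theorems; see \cite{Shi} for the first and \cite[Chapter 13]{MR} for the others.
\begin{itemize}
\item (Shirshov) If a PI ring is generated by $x_1,\ldots,x_k$, there is $h\geq1$ such that each word in the generators is an integer combination of words of the same length of the form $w_1^{e_1}\cdots w_h^{e_h}$, where $|w_i|\leq h$.
\item (Kaplansky) The primitive quotients of a PI ring are central simple algebras of bounded degree.
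\item (Razmyslov) For each $e\geq1$ there is a multilinear integer polynomial $f_e$ whose values on any central simple algebra of degree $e$ are central and not all zero. It vanishes on those of smaller degree.
\end{itemize}

A word has \textit{period} $\tau$ if it is a subword of a power of a word of length $\tau$. Let $\cW_c$ be the set of words of length at most $c$ which are concatenations of at most $h$ pieces, each with a period at most $h$. The empty word stands for $1$. This set is closed under taking prefixes and suffixes, and it has $O((c+1)^h)$ elements. By Shirshov's theorem, its integer span contains all words of length at most $c$.

\subsection{\textbf{Elementary groups}}
Let $n\geq3$. The group $EL_n(R)$ is generated by the elementary matrices $E_{ij}(r)$. For distinct $i,l,j$ we have
\begin{equation}\label{eq:comm}
[E_{il}(r),E_{lj}(r')]=E_{ij}(rr').
\end{equation}
If $x_1,\ldots,x_k$ generate $R$, then the matrices $E_{ij}(1)$ and $E_{ij}(x_l)$ form a finite generating set $S$. Cutting a nonempty word $w$ repeatedly in halves, we see from \eqref{eq:comm} that $E_{ij}(w)$ has $S$-length $O(|w|^2)$.

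\begin{lem}\label{lem:index}
Let $J$ be an ideal of finite index in a finitely generated ring $R$. Then $J^2$ has finite index, and the matrices $E_{ij}(r)$, $r\in J$, generate a subgroup of finite index in $EL_n(R)$.
\end{lem}

\begin{proof}
The ideal $J$ is finitely generated, because a finite ring is finitely presented. So $J/J^2$ is a finitely generated bimodule over $R/J$, and $\bar R=R/J^2$ is finite. The subgroup in question contains the normal closure of the $E_{ij}(J^2)$; see \cite[Lemma 8]{Vas81}. The quotient of $EL_n(R)$ by this normal closure is a quotient of the Steinberg group $St_n(\bar R)$.

A finite ring has stable rank one. Hence $K_2(n,\bar R)\to K_2(\bar R)$ is injective for $n\geq3$ \cite{vdK,ST}, and so $K_2(n,\bar R)$ is central in $St_n(\bar R)$. Thus $St_n(\bar R)$ is a perfect group whose center has finite index. It is finite by Schur's theorem.
\end{proof}

\section{\textbf{Averages over Heisenberg groups}}\label{sec:heis}

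In this section $B$ is a complex Banach space of nontrivial type. Let $\cI,\cJ$ be finite sets, and let $H$ be an $\cI\times\cJ$ matrix of linear isometries of $B$, for instance of scalars in the unit circle $\T$. It defines an operator of norm at most $1$,
\[
\cF_H\colon L^2(\cI;B)\to L^2(\cJ;B),\qquad(\cF_H\xi)_j=\E_i\,H(i,j)\xi_i .
\]

\begin{lem}\label{lem:scalar}
For each $\sigma<1$ there is $M=M(B,\sigma)$ with the following property. If $|\cJ|>M$, and if $H\colon\cI\times\cJ\to\T$ satisfies $|\E_iH(i,j)\overline{H(i,j')}|\leq\sigma$ for all $j\neq j'$, then $\|\cF_H\|<1$.
\end{lem}

\begin{proof}
Suppose that $\|\cF_H\|=1$. Passing to an ultrapower of $B$, we find $\xi$ and $\eta=\cF_H\xi$, both of norm $1$. Since $\|\eta_j\|\leq\E_i\|\xi_i\|\leq1$, all $\eta_j$ and all $\xi_i$ are unit vectors. A norming functional $\phi_j$ of $\eta_j$ must then satisfy $\phi_j(\xi_i)=\overline{H(i,j)}$ for all $i$. For $j\neq j'$ this gives $|\phi_j(\eta_{j'})|\leq\sigma$, and hence $\|\eta_j-\eta_{j'}\|\geq1-\sigma=:6\varepsilon$.

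We now use Maurey's sampling method. Choose $t$ with $2Kt^{1/p-1}\leq\varepsilon$, and draw $i_1,\ldots,i_t\in\cI$ independently. By symmetrization and the type inequality, the error
\[
\Big\|\eta_j-\frac1t\sum_lH(i_l,j)\xi_{i_l}\Big\|
\]
has expectation at most $\varepsilon$. So for some sample it is at most $2\varepsilon$ for at least half of the $j$. For these $j$, the points $(H(i_l,j))_l\in\T^t$ are $2\varepsilon$-separated in the supremum norm. This bounds $|\cJ|$ in terms of $t$ and $\varepsilon$.
\end{proof}

\subsection{\textbf{Localization}}
For $f\in C^\infty(\T)$, let $\|f\|_A$ be the $\ell^1$ norm of its Fourier coefficients. We recall a lemma of Wiener: if $f$ is smooth near $\zeta_0$, then $f-f(\zeta_0)$ agrees near $\zeta_0$ with a smooth function of arbitrarily small norm $\|\cdot\|_A$. Indeed, its product $u$ with a bump function of width $\delta$ satisfies $\|u\|_A\leq C(\|u\|_2+\|u'\|_2)=O(\delta^{1/2})$.

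In particular, we can fix $\beta\in C^\infty(\T)$ with $\|\beta\|_A\leq3/4$ and $\beta(\zeta)=(1+\zeta)^{-1}$ near $1$. The function
\[
\gamma(\zeta)=1-(1+\zeta)\beta(\zeta)
\]
vanishes near $1$. Let $\alpha$ be an affine isometric action of $\Gamma$ with linear part $\rho$. For $z\in\Gamma$ and $\xi\in B$, put $D_l=\alpha(z^{2^l})\xi-\xi$. Then $D_{l+1}=(1+\rho(z^{2^l}))D_l$, so that $D_l=\rho(\gamma(z^{2^l}))D_l+\rho(\beta(z^{2^l}))D_{l+1}$. Iteration gives
\begin{equation}\label{eq:dyadic}
\alpha(z)\xi-\xi=\sum_{l=0}^{m-1}\rho\big(\beta_l\,\gamma(z^{2^l})\big)D_l+\rho(\beta_m)D_m ,
\end{equation}
where $\beta_l\in\ell^1(\langle z\rangle)$ and $\|\beta_l\|_1\leq(3/4)^l$.

Let $Z$ be a countable abelian group. We call $\psi\in\ell^1(Z)$ \textit{smooth} if $\psi=f(z_1,\ldots,z_r)$ for some $z_i\in Z$ and $f\in C^\infty(\T^r)$.

\begin{lem}\label{lem:local}
Let $z\in Z$. For each character $\chi$ of $Z$ with $\chi(z)\in\supp\gamma$, suppose given a finite matrix $\kappa_\chi$ over $Z$ with $\|\cF_{\chi\circ\kappa_\chi}\|<1$. Then there is $\theta<1$ such that $\gamma(z)$ is a finite sum of smooth elements $\psi$ with the following property. To each $\psi$ corresponds one of the matrices $\kappa=\kappa_\chi$, and for every isometric representation $\pi$ of $Z$ on $B$, the operator $\cF_{\pi\circ\kappa}$ has norm at most $\theta$ on functions with values in $\pi(\psi)B$.
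\end{lem}

\begin{proof}
Fix $\chi$, and put $2\varepsilon=1-\|\cF_{\chi\circ\kappa_\chi}\|$. For each entry $y$ of $\kappa_\chi$, choose $u_y$ with $\|u_y\|_A\leq\varepsilon$ and $u_y(\zeta)=\zeta-\chi(y)$ near $\chi(y)$. If the Fourier transform of $\psi$ is supported in a small enough neighborhood of $\chi$, then $(y-\chi(y))\psi=u_y(y)\psi$ for all these $y$. Thus $\pi(y)-\chi(y)$ has norm at most $\varepsilon$ on $\pi(\psi)B$, and $\cF_{\pi\circ\kappa_\chi}$ has norm at most $1-\varepsilon$ there.

Finitely many such neighborhoods cover the compact set $\{\chi:\chi(z)\in\supp\gamma\}$. They are defined by the values of characters at finitely many elements, so we can take a smooth partition of unity and multiply it by $\gamma(z)$.
\end{proof}

\subsection{\textbf{Two estimates}}
Let $X,Y,Z$ be abelian subgroups of $\Gamma$ such that $[X,Y]\subset Z$ and $Z$ commutes with $X$ and $Y$. Take finite families $(g_i)$ in $X$ and $(h_j)$ in $Y$. The link with the operators $\cF_H$ is the identity
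\begin{equation}\label{eq:link}
\E_{i,j}\,\rho(g_ih_j)\xi=\E_j\,\rho(h_j)\Big(\E_i\,\rho([g_i,h_j])\,\rho(g_i)\xi\Big).
\end{equation}

\begin{prop}\label{prop:heis}
There are $C$ and $\theta<1$, depending only on $B$, for which the following holds. Let $g_1,\ldots,g_m\in X$ and $h_1,\ldots,h_m\in Y$, and suppose that $[g_i,h_j]=z_{i-j}$ depends only on $i-j$. Let $\mu_X,\mu_Y,\mu_Z$ be finitely supported probability measures on $X,Y,Z$. Suppose that they are $8^{-m}$-invariant under the $g_i$, the $h_j$, and the $z_t$ with $t<0$, respectively. Let $\mu$ be $\mu_X\mu_Z\mu_Y$ or $\mu_Y\mu_Z\mu_X$. Then for every affine isometric action $\alpha$ on $B$ and every $\xi\in B$,
\[
\|\alpha(\mu z_0)\xi-\alpha(\mu)\xi\|\leq C\theta^m\max_{0\leq l\leq m}\|\alpha(z_0^{2^l})\xi-\xi\|.
\]
\end{prop}

\begin{proof}
First regard $z_0,z_1,\ldots$ as a basis of a free abelian group, and put
\[
\kappa_m(I,J)=\prod_{i\geq j}z_{i-j}^{I_iJ_j}\qquad(I,J\in\{0,1\}^m).
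\]
We claim that, uniformly over isometric representations $\pi$ of this group on $B$,
\begin{equation}\label{eq:fft}
\|\pi(\gamma(z_0))\,\cF_{\pi\circ\kappa_m}\|\leq C\theta^m .
\end{equation}
Let $\chi(z_0)\in\supp\gamma$. The inner product of the columns $J\neq J'$ of $\chi\circ\kappa_m$ is
\[
\prod_{i=1}^m\frac12\Big(1+\prod_{j\leq i}\chi(z_{i-j})^{J_j-J'_j}\Big).
\]
At the first $i$ with $J_i\neq J'_i$, the factor has modulus at most $\sigma:=\max_{\zeta\in\supp\gamma}|1+\zeta|/2<1$. Fix $m_0$ with $2^{m_0}>M(B,\sigma)$. By Lemma~\ref{lem:scalar}, we can apply Lemma~\ref{lem:local} with $\kappa_\chi=\kappa_{m_0}$ for all $\chi$. We obtain $\theta_0<1$ and finitely many summands $\psi$, all independent of $m$ and $\pi$.

Split $I=(I',I'')$ and $J=(J',J'')$ after the first $m_0$ coordinates. Then
\[
\kappa_m(I,J)=\kappa_{m-m_0}(I'',J'')\,\tau(I'',J')\,\kappa_{m_0}(I',J')
\]
for certain group elements $\tau(I'',J')$. So $\cF_{\pi\circ\kappa_m}$ is the composition of $\cF_{\pi\circ\kappa_{m_0}}$ in the first variables, a pointwise isometry, and $\cF_{\pi\circ\kappa_{m-m_0}}$ in the remaining variables. All three preserve functions with values in $\pi(\psi)B$. On such functions the norm is therefore at most $\theta_0^{\lfloor m/m_0\rfloor}$. Summing over $\psi$ proves \eqref{eq:fft}.

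Now let $\mu=\mu_X\mu_Z\mu_Y$. The vector to be estimated is $\rho(\mu)(\alpha(z_0)\xi-\xi)$. By \eqref{eq:dyadic}, it suffices to show that $\|\rho(\mu\,\gamma(z_0^q))\|$ is exponentially small in $m$, uniformly for $1\leq q\leq2^m$. Put $g^I=\prod g_i^{qI_i}$ and $h^J=\prod h_j^{J_j}$. By the invariance assumptions, we may replace $\mu$ by $\mu_X(\E_{I,J}\,g^Ih^J)\mu_Z\mu_Y$. We rewrite the middle factor by \eqref{eq:link}. In
\[
[g^I,h^J]=\prod_{i,j}z_{i-j}^{qI_iJ_j},
\]
the factors with $i<j$ can be absorbed by $\mu_Z$. The total $\ell^1$ error of these replacements is at most $3m^22^m8^{-m}$. What remains is bounded by \eqref{eq:fft}, with $\pi(z_t)=\rho(z_t^q)$ for $t<m$.

For the other order, apply the result to the families $h_{m+1-i}$ and $g_{m+1-j}^{-1}$. Their commutators are again $z_{i-j}$.
\end{proof}

In the second estimate, the abelian group is the additive group of a ring.

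\begin{lem}\label{lem:ideal}
Every finitely generated ring $R$ has an ideal $J$ of finite index with the following property. For each $z\in J$, the hypothesis of Lemma~\ref{lem:local} holds for $Z=(R,+)$ with matrices of the form $(xy)_{x\in F,\,y\in F'}$, where $F,F'\subset R$ are finite. It also holds with matrices of the form $(yx)_{x\in F,\,y\in F'}$.
\end{lem}

\begin{proof}
Let $M=M(B,1/2)$. Up to isomorphism, $R$ has finitely many left and right modules with at most $M$ elements. Let $J$ be the intersection of their annihilators.

Suppose that $z\in J$ and $\chi(z)\neq1$. The left ideal $\{y:\chi(Ry)=1\}$ does not contain $z$, so its index exceeds $M$. Choose a finite set $F'$ of more than $M$ elements in distinct cosets. The characters $x\mapsto\chi(xy)$, $y\in F'$, are distinct. On a suitable F{\o}lner set $F$ of $(R,+)$, their pairwise inner products have modulus at most $1/2$. Lemma~\ref{lem:scalar} applies. The second assertion is symmetric.
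\end{proof}

\section{\textbf{Proof of Theorem \ref{thm:F}}}\label{sec:F}

Let $\alpha$ be an affine isometric action of $\Gamma=EL_n(R)$ on $B$, with linear part $\rho$. By Lemma~\ref{lem:soft}(i), it suffices to find almost fixed points. We may assume that $B$ and $\rho$ are complex, by complexifying and taking real parts at the end. The argument below is run twice: first for $R=\Z$, with no ring generators, and then for general $R$.

\subsection{\textbf{Sizes and measures}}
Let $d$ be a large integer. Choose an integer $s=s(d)\geq1$ such that every word of length $c\leq d^5$ is an integer combination of words in $\cW_c$ with coefficients of $\ell^1$ norm at most $2^s$. For $R=\Z$ take $s=1$.

An element of $R$ has \textit{size at most} $c$ if it is an integer combination of words of length at most $c$, with coefficients of $\ell^1$ norm at most $2^{sc}$. The size of a matrix is the largest size of an entry. A product of matrices of sizes $c$ and $c'$ has size at most $c+c'+O(1)$. A fixed element has size $O(1)$. We have
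\begin{equation}\label{eq:growth}
\|\alpha(E_{ij}(r))0\|\leq d^{O(1)}\qquad\text{if $r$ has size at most $d^5$.}
\end{equation}
For $R=\Z$, use the binary expansion of $r$ and the fact that $E_{ij}(2^t)$ has $S$-length $O(t^2+1)$. For general $R$, write $r$ as a sum of $d^{O(1)}$ terms $tw$, with $t\in\Z$ and $w\in\cW_{d^5}$. Then $E_{ij}(tw)=[E_{il}(t),E_{lj}(w)]$, and $EL_n(\Z)$ has bounded orbits by the first run. The two runs differ only here.

Partition the indices into the blocks $\{1\}$, $\{2\}$, $\{3,\ldots,n\}$. Let $X_1,\ldots,X_6$ be the abelian groups of block elementary matrices in the block positions
\[
(1,2),\quad(1,3),\quad(2,3),\quad(2,1),\quad(3,1),\quad(3,2).
\]
With subscripts modulo $6$, the group $X_\nu$ commutes with $X_{\nu\pm1}$, and $[X_{\nu-1},X_{\nu+1}]\subset X_\nu$. For an integer $c\in[d,d^4]$, define a probability measure on $X_\nu$ by
\begin{equation}\label{eq:P}
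P_\nu^c=\prod_{(p,q)}\ \prod_{w\in\cW_c}\ \prod_{0\leq t<sc}\frac{1+E_{pq}(2^tw)}2\ \in\ell^1(\Gamma),
\end{equation}
where $(p,q)$ runs over the matrix positions of $X_\nu$. Thus each word receives an independent uniform coefficient in $[0,2^{sc})$. We write $P_\nu=P_\nu^d$. Elements of the support of $P_\nu^c$ have size at most $c+O(\log d)$. By the choice of $s$,
\begin{equation}\label{eq:inv}
\|gP_\nu^c-P_\nu^c\|_1\leq4n\,2^{c'-c}\qquad\text{if $g\in X_\nu$ has size at most $c'<c$.}
\end{equation}
Applying this to commutators, we get, for $d\leq a\leq d^4/4$,
\begin{equation}\label{eq:swap}
\|g\,P_\nu^{4a}P_{\nu\pm1}^a-P_\nu^{4a}P_{\nu\pm1}^a\,g\|_1\leq2^{-d/2}\qquad\text{if $g\in X_{\nu\mp1}$ has size at most $2a$.}
\end{equation}

A quantity is \textit{negligible} if it is $O(d^{-A})$ for every $A$, uniformly in the parameters which vary with $d$. For probability measures we write $\mu\approx\mu'$ if
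\[
\|\alpha(\mu)\xi-\alpha(\mu')\xi\|\leq\varepsilon_d(1+\|\xi\|)\qquad(\xi\in B)
\]
with $\varepsilon_d$ negligible. Every probability measure below is supported on products of $d^{O(1)}$ elementary matrices of size at most $d^5$. So by \eqref{eq:growth}, the relation $\approx$ is preserved by multiplication on either side and by chains of $d^{O(1)}$ steps. It also holds whenever $\|\mu-\mu'\|_1$ is negligible.

\subsection{\textbf{Changing the sizes}}

\begin{lem}\label{lem:move}
Let $a,b,c,c+1\in[d,d^4]$ and $c+1\leq a+b-d/2$. Then
\[
P_{\nu\mp1}^aP_\nu^cP_{\nu\pm1}^b\approx P_{\nu\mp1}^aP_\nu^{c+1}P_{\nu\pm1}^b .
\]
\end{lem}

\begin{proof}
Pass from $P_\nu^c$ to $P_\nu^{c+1}$ by inserting the missing factors of \eqref{eq:P} in order of increasing $t$. Consider the step which inserts $(1+z_0)/2$, where $z_0=E_{pq}(2^tw)$. Let $\mu_Z$ be the measure on $X_\nu$ before this step. It has $P_\nu^c$ as a convolution factor. It also has the uniform measure on $E_{pq}(ew)$, $0\leq e<2^t$, as a convolution factor.

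Choose $l$ in the block which contains neither $p$ nor $q$. Proposition~\ref{prop:heis} allows both orders, so we may assume that the superscript $a$ belongs to the position $(p,l)$, and $b$ to $(l,q)$. We apply the proposition in one of two ways.

\textit{Case 1: $t\geq d/2$.} Write $w=uv$ with $u\in\cW_a$ and $v\in\cW_b$. Let $m$ be the largest integer with $12m^2\leq\min(t,sd/2)$. The integers $e$ with
\[
0\leq e\leq sa-4m,\qquad0\leq t-e\leq sb-4m
\]
form an interval of length at least $\min(t,sd/2)-8m\geq4m^2$. Choose $e_1,\ldots,e_m$ in it with $e_{i+1}=e_i+4m$. Put $g_i=E_{pl}(2^{e_i}u)$ and $h_j=E_{lq}(2^{t-e_j}v)$. Then $[g_i,h_j]=E_{pq}(2^{t+4m(i-j)}w)$. The required invariances hold with error $2^{1-4m}\leq8^{-m}$.

\textit{Case 2: $t<d/2$.} Then $w$ has length $c+1$. The positions at which $w$ can be cut into a prefix of length at most $a$ and a suffix of length at most $b$ form an interval of length at least $d/2$. A subinterval of length at least $d/(2h)$ lies in one periodic piece of $w$, of period $\tau\leq h$. In it choose $m=\lfloor d/(8h^2)\rfloor$ cuts $w=u_iv_i$ with $|u_{i+1}|=|u_i|+\tau$.

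The word $u_iv_j$ is obtained from $w$ by changing the length of that piece by $\tau(i-j)$. It depends only on $i-j$, and it lies in $\cW_c$ if $i<j$. Put $g_i=E_{pl}(2^tu_i)$ and $h_j=E_{lq}(v_j)$. The required invariances hold with error $2^{1-d/2}\leq8^{-m}$.

In both cases, by \eqref{eq:growth}, the step moves the image of $\xi$ by at most $\theta^md^{O(1)}(1+\|\xi\|)$. There are $d^{O(1)}$ triples $(p,q,w)$. For each, the sum of $\theta^{m+1}$ over $t$ is at most
\[
d\,\theta^{d/(8h^2)}+\sum_{t\geq d/2}\theta^{\sqrt{t/12}}+sd^4\,\theta^{\sqrt{sd/24}} .
\]
This is negligible, uniformly in $s\geq1$.
\end{proof}

The abelian groups $X_2X_3$ and $X_6X_5$ are normalized by $X_1$ and $X_4$. Put
\[
N^+(c,b)=P_2^cP_3^b,\qquad N^-(c,b)=P_6^cP_5^b .
\]
We have two rules, valid up to $\approx$.
\begin{enumerate}[(A)]
\item $N^\pm(a,4a)$ commutes with $P_4$, and $N^\pm(4a,a)$ commutes with $P_1$.
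\item The products $P_1N^\pm(c,b)P_4$ and $P_4N^\pm(c,b)P_1$ do not depend on $c,b\in[d,d^4]$.
\end{enumerate}
Rule (A) is \eqref{eq:swap}. For (B), Lemma~\ref{lem:move} lets us increase the smaller of $c$ and $b$ by one, until both equal $d^4$.

Let $D=d^3$, and define
\[
W=P_1P_2^{4d}P_3\;P_6P_5^{4d}P_4,\qquad V^\pm=N^\pm(D,4D),\qquad V=V^+V^-,\qquad L=P_4P_1 .
\]

\begin{lem}\label{lem:power}
$W^{d+1}\approx V^d\,P_1L^dVP_4$.
\end{lem}

\begin{proof}
By (A) and (B),
\begin{align*}
W&\approx N^+(4d,d)\,P_1N^-(d,4d)P_4\approx N^+(4d,d)\,P_1V^-P_4\\
&\approx P_1N^+(4d,d)P_4\,V^-\approx P_1V^+P_4\,V^-\approx P_1VP_4 .
\end{align*}
Hence $W^{d+1}\approx P_1(VL)^dVP_4$. The same rules give, for $d\leq a\leq d^4/4$,
\begin{equation}\label{eq:oneside}
N^\pm(a,4a)L\approx P_4N^\pm(a,4a)P_1\approx P_4N^\pm(4d,d)P_1\approx LN^\pm(4d,d).
\end{equation}

Let $g$ lie in the support of $P_1L^j$ for some $j\leq d$, or let $g=1$. Then $g$ and $g^{-1}$ have size $O(d^2)$. Put $\mu^\pm=g^{-1}V^\pm g$. By \eqref{eq:inv}, the measure $\mu^\pm$ absorbs $N^\pm(d,4d)$ and is absorbed by $N^\pm(5D,20D)$, with negligible $\ell^1$ errors. Using \eqref{eq:oneside}, we get
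\[
\mu^\pm L\approx\mu^\pm N^\pm(d,4d)L\approx\mu^\pm N^\pm(5D,20D)L\approx N^\pm(5D,20D)L\approx LN^\pm(4d,d).
\]
Therefore $g^{-1}VgL=\mu^+\mu^-L\approx LN^+(4d,d)N^-(4d,d)$, and the right side does not depend on $g$. Comparison with $g=1$ gives $gVL\approx VgL$. Averaging over $g$ gives $P_1L^j\,VL\approx VP_1L^{j+1}$. Applying this for $j=0,\ldots,d-1$, we obtain $P_1(VL)^d\approx V^dP_1L^d$.
\end{proof}

\subsection{\textbf{Almost fixed points}}
Let $J$ be the ideal of Lemma~\ref{lem:ideal}.

\begin{lem}\label{lem:contract}
For each fixed $r_0\in J$ we have $E_{21}(r_0)V^d\approx V^d$.
\end{lem}

\begin{proof}
Put $z=E_{21}(r_0)$, and let $1\leq q\leq2^d$. We first show that $\|\rho(\gamma(z^q)V^d)\|$ is negligible. Apply Lemmas~\ref{lem:ideal} and \ref{lem:local} to $r_0$. Fix one summand and its matrix $(xy)_{x\in F,\,y\in F'}$. These data, and $\theta$, do not depend on $d$ or $q$. Let $\psi\in\ell^1(\Gamma)$ be the image of the summand under the homomorphism $r\mapsto E_{21}(qr)$. Put
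\[
\Phi=\E_{x\in F,\,y\in F'}\ E_{23}(qx)E_{31}(y)\ \in\ell^1(\Gamma).
\]
By \eqref{eq:link}, $\|\rho(\Phi\psi)\xi\|\leq\theta\|\rho(\psi)\xi\|$ for all $\xi$.

By \eqref{eq:inv}, $\|V-V^+\Phi V^-\|_1$ is negligible. The element $\psi$ is a fixed smooth function of finitely many elements of $X_4$ of size $d+O(1)$, and its Fourier coefficients have a finite first moment. So by \eqref{eq:swap}, $\|\psi V^\pm-V^\pm\psi\|_1$ is negligible. Also, $\psi$ commutes with $\Phi$. For some negligible $\varepsilon_d$, we conclude that
\[
\|\rho(\psi V)\xi\|\leq\|\rho(\Phi\psi V^-)\xi\|+\varepsilon_d\|\xi\|\leq\theta\|\rho(\psi)\xi\|+2\varepsilon_d\|\xi\| .
\]
Iteration gives $\|\rho(\psi V^d)\|\leq\theta^d\|\psi\|_1+2d\varepsilon_d$. Summing over $\psi$ proves the assertion.

Now let $\eta\in B$, and apply \eqref{eq:dyadic} to $\xi=\alpha(V^d)\eta$ with $m=d$. By \eqref{eq:swap}, $z^qV^d\approx V^dz^q$. So for $q=2^l$, the vector $D_l$ equals $\rho(V^d)(\alpha(z^q)\eta-\eta)$, up to a negligible multiple of $1+\|\eta\|$. By the assertion above, \eqref{eq:growth}, and $\|\beta_d\|_1\leq(3/4)^d$, every term of \eqref{eq:dyadic} is bounded by a negligible multiple of $1+\|\eta\|$.
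\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:F}]
Put $\xi_d=\alpha(W^{d+1})0$. The elements $g$ with $\|\alpha(g)\xi_d-\xi_d\|\to0$ form a subgroup $H$. By \eqref{eq:inv}, it contains $X_1$ and $X_2$. By Lemmas~\ref{lem:power} and \ref{lem:contract}, it contains $E_{21}(J)$.

Consider the reflection $\nu\mapsto4-\nu$ of the subscripts. It takes $W$ to
\[
W'=P_3P_2^{4d}P_1\;P_4P_5^{4d}P_6 ,
\]
and $W'\approx W$ by \eqref{eq:swap}. The proof of Lemma~\ref{lem:power} is unchanged by this reflection. The reflected form of Lemma~\ref{lem:contract} concerns $z=E_{p2}(r_0)$ with $p\geq3$. Its proof is also the same, using $[E_{12}(qx),E_{p1}(-y)]=E_{p2}(qyx)$ and the last assertion of Lemma~\ref{lem:ideal}. Hence $H$ also contains $X_3$ and $E_{p2}(J)$ for $p\geq3$.

By \eqref{eq:comm}, $H$ contains $E_{ij}(J^2)$ for all $i\neq j$. It has finite index by Lemma~\ref{lem:index}. Fix representatives $g_1,\ldots,g_l$ of $\Gamma/H$. The displacement of $\E_i\,\alpha(g_i)\xi_d$ by any element of $\Gamma$ tends to zero. Lemma~\ref{lem:soft}(i) completes the proof.
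\end{proof}

\section{\textbf{Quasi-cocycles and property $\FFT$}}\label{sec:FF}

Let $R$ be a finitely generated PI ring and $\Gamma=EL_n(R)$. Let $b$ be a quasi-cocycle of defect $\Delta$ for an isometric representation $\rho$ on a space $B$ of nontrivial type.

The quotient $B/B^{\rho(\Gamma)}$ has nontrivial type, and it has no nonzero invariant vector. Indeed, if the class of $\xi$ is invariant, then $g\mapsto\rho(g)\xi-\xi$ is a bounded homomorphism to $B^{\rho(\Gamma)}$, hence zero. So for Theorem~\ref{thm:main}(i) we may assume that $B^{\rho(\Gamma)}=0$. Theorem~\ref{thm:F} and Lemma~\ref{lem:soft}(ii) give
\begin{equation}\label{eq:gap}
\|\xi\|\leq C\max_{s\in S}\|\rho(s)\xi-\xi\|\qquad(\xi\in B).
\end{equation}
We identify $R\subset R^\N$ and $\Gamma\subset\Gamma^\N$ with the constant sequences.

\subsection{\textbf{Elementary matrices}}

\begin{prop}\label{prop:elem}
The map $b$ is bounded on the set of elementary matrices.
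\end{prop}

\begin{proof}
Otherwise there is $r=(r_m)\in R^\N$ with $0<\lambda_m:=\max_{i\neq j}\|b(E_{ij}(r_m))\|\to\infty$. The subring $R'\subset R^\N$ generated by $R$ and $r$ is a finitely generated PI ring. The group $\Gamma'=EL_n(R')\subset\Gamma^\N$ is generated by $\Gamma$ and the $E_{ij}(r)$. Hence $\|b(g_m)\|=O(\lambda_m)$ for each $g=(g_m)\in\Gamma'$.

The group $\Gamma'$ acts coordinatewise on an ultrapower $B_\omega$, and $c(g)=(b(g_m)/\lambda_m)_\omega$ is a cocycle. It vanishes on $\Gamma$, but not on all the $E_{ij}(r)$. By Theorem~\ref{thm:F} for $R'$, it is the coboundary of a vector $\xi\in B_\omega$. This vector is $\Gamma$-invariant. Since \eqref{eq:gap} holds in $B_\omega$, we get $\xi=0$, a contradiction.
\end{proof}

\subsection{\textbf{A chain of ideals}}
Over a commutative ring, $EL_n$ is normal in $GL_n$ by Suslin's theorem \cite{Sus}. We need a substitute for PI rings. Results of this kind go back to Golubchik and Mikhalev \cite{GM}. We prove the form that we use, by the localization method of Suslin and Vaserstein \cite{Sus,Vas81}.

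\begin{lem}\label{lem:suslin}
Let $A$ be a ring with center $C$, let $n\geq3$, and let $v\in A^n$ be a column. Suppose that for each maximal ideal $\fm$ of $C$ there is $h\in EL_n(A)$ such that some coordinate of $hv$ is invertible in $A_\fm$. Then $1+vw\in EL_n(A)$ for every row $w$ with $wv=0$.
\end{lem}

\begin{proof}
Suppose first that $w$ has a zero coordinate, say $w_n=0$. Write $v=v'+e_nv_n$. Then
\[
1+vw=[1+v'e_n^{T},\,1+e_nw]\,(1+e_nv_nw)\in EL_n(A).
\]

The map $w\mapsto1+vw$ is a homomorphism on the group of rows with $wv=0$. So the elements $c\in C$ such that $1+cvw\in EL_n(A)$ for all these rows form an ideal. This ideal does not change when $v$ is replaced by $hv$. Given $\fm$, we may therefore assume that $v_1$ is invertible in $A_\fm$. Then $uv_1=c$ for some $u\in A$ and $c\in C\setminus\fm$.

The row $cw$ is the sum of the rows $w_j(ce_j^T-v_ju\,e_1^T)$, $j\geq2$, and a row supported on the first coordinate. Each summand annihilates $v$ and has a zero coordinate. Hence $c$ belongs to our ideal. The ideal lies in no $\fm$, so it contains $1$.
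\end{proof}

We write $GL_n(A,I)$ for the kernel of $GL_n(A)\to GL_n(A/I)$.

\begin{prop}\label{prop:chain}
Every PI ring $A$ has ideals $0=I_0\subset I_1\subset\cdots\subset I_l=A$ such that, for $n\geq3$ and $1\leq j\leq l$, the image of $GL_n(A,I_j)$ in $GL_n(A/I_{j-1})$ normalizes $EL_n(A/I_{j-1})$.
\end{prop}

\begin{proof}
A conjugate $gE_{ij}(r)g^{-1}$ has the form $1+vw$, where $v$ is a column of $g$ and $wv=0$. So it suffices to check the hypothesis of Lemma~\ref{lem:suslin} for the columns of the relevant matrices $g$.

We use induction on an upper bound $e$ for the degrees of the primitive quotients of $A$. The case $e=0$ is the zero ring. Let $I_1$ be the Jacobson radical. Matrices in $GL_n(A,I_1)$ have invertible diagonal entries, so the lemma applies to them.

Replace $A$ by $A/I_1$. Now $A$ is a subdirect product of central simple algebras of degree at most $e$, so the values of $f_e$ lie in its center $C$. Let $I$ be the ideal that they generate. The primitive quotients of $A/I$ have degree less than $e$. By induction, it remains to treat a column $v$ of a matrix in $GL_n(A,I)$.

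Fix $\fm$. If $I_\fm$ lies in the Jacobson radical of $A_\fm$, then a coordinate of $v$ is invertible in $A_\fm$. Otherwise some primitive ideal $P$ of $A_\fm$ does not contain $I_\fm$. By multilinearity, the values of $f_e$ on $A_\fm$ lie in the local ring $C_\fm$. On the central simple algebra $A_\fm/P$, the polynomial $f_e$ takes a nonzero central value, and hence the value $1$. An element of $C_\fm$ congruent to $1$ modulo $P$ is a unit. After scaling, we thus have $f_e(a_1,a_2,\ldots)=1$ with $a_i\in A_\fm$.

The map $\tau(y)=f_e(ya_1,a_2,\ldots)$ from $A_\fm$ to $C_\fm$ is $C_\fm$-linear. It sends $1$ to $1$, and it maps each ideal into itself. Primitive ideals of $A_\fm$ are maximal. If $P'\neq P$ were another one, we could write $1=y+y'$ with $y\in P$ and $y'\in P'$. Then $1=\tau(y)+\tau(y')$ would be a sum of two nonunits of $C_\fm$. So $P$ is the only maximal ideal of $A_\fm$, and it is the Jacobson radical.

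The ideal $\fm A_\fm$ is proper, since $\tau$ maps it into $\fm C_\fm$. Hence it lies in $P$, and $A\to A_\fm/P$ is onto. The ring $A_\fm/P$ has stable rank one, and $v$ is unimodular. So there are $t_j\in A$ such that $v_1+\sum_{j\geq2}t_jv_j$ is invertible modulo $P$, and therefore in $A_\fm$. This is the hypothesis of Lemma~\ref{lem:suslin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\upshape(i)}]
Let $A=R^\N$, which is a PI ring, and let $G=\Gamma^\N\subset GL_n(A)$. Consider the subgroup
\[
\Lambda=\{(g_m)\in G:\ \sup_m\|b(g_m)\|<\infty\}.
\]
We must show that $\Lambda=G$. By Proposition~\ref{prop:elem}, $\Lambda$ contains $EL_n(A)$.

As in \cite[Proposition 6.6]{Mim11}, expanding $b(sg)=b(g\cdot g^{-1}sg)$ in two ways gives
\[
\|\rho(s)b(g)-b(g)\|\leq\|b(s)\|+\|b(g^{-1}sg)\|+2\Delta\qquad(s,g\in\Gamma).
\]
Together with \eqref{eq:gap}, this shows that every $g\in G$ with $g^{-1}Sg\subset\Lambda$ belongs to $\Lambda$.

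Take the ideals of Proposition~\ref{prop:chain}, and put $G_j=G\cap GL_n(A,I_j)$. The group $G_0$ is trivial. Suppose that $G_{j-1}\subset\Lambda$, and let $g\in G_j$. Since elementary matrices lift from $A/I_{j-1}$ to $A$, we have
\[
g^{-1}Sg\subset EL_n(A)\,G_{j-1}\subset\Lambda .
\]
So $g\in\Lambda$. By induction, $G=G_l\subset\Lambda$.
\end{proof}

\section{\textbf{The trivial part}}\label{sec:triv}

In this section rings are commutative. We place $SL_2$ in the upper left corner of $SL_n$, $n\geq3$. We use the following known results.
\begin{enumerate}[(a)]
\item For $R=\Z[x_1,\ldots,x_k]$ we have $SL_n(R)=EL_n(R)$ \cite{Sus}. Every element of this group is a product of a bounded number of elementary matrices and elements of $SL_2(R)$ (Vaserstein \cite{Vas06}; see \cite[\S5]{Mim11}).
\item For any ring $C$, let $[a,b]\in SL_3(C)/EL_3(C)$ be the class of a matrix in $SL_2(C)$ with first row $(a,b)$. These Mennicke symbols satisfy $[a,b+ra]=[a,b]=[b,a]$ and $[a,bb']=[a,b][a,b']$; see \cite[Chapter VI]{Lam}.
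\item If a matrix in $SL_3(C[T])$ lies in $EL_3(C[T][1/f])$ for a monic polynomial $f$, then it lies in $EL_3(C[T])$; see \cite{Sus} and \cite[Chapter VI]{Lam}. In particular, this applies to a matrix in $SL_2(C[T])$ with a monic entry.
\end{enumerate}

\begin{prop}\label{prop:qm}
For $R=\Z[x_1,\ldots,x_k]$ and $n\geq3$, every quasi-homomorphism $\varphi\colon SL_n(R)\to\mathbb R$ is bounded.
\end{prop}

\begin{proof}
Elementary matrices are commutators, so $\varphi$ is bounded on them. By (a), it suffices to bound $\varphi$ on $SL_2(R)$. For each unimodular pair $(a,b)$, let $\varphi(a,b)$ be the value of $\varphi$ at a chosen matrix with this first row. Another choice changes the value by $O(1)$.

\textit{Step 1: an exact symbol.} Apply each identity in (b) over the universal ring generated by the entries of the matrices involved, and then specialize. The number of elementary factors in the identity is then uniformly bounded. Hence, with uniformly bounded errors, $\varphi(a,b)$ is symmetric, depends only on $b$ modulo $a$, and takes products in either variable to sums. The limit
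\[
\psi(a,b)=\lim_{l\to\infty}\varphi(a,b^l)/l
\]
therefore exists, and $\psi-\varphi$ is bounded. We have exactly $\psi(a,b+ra)=\psi(a,b)$ and $\psi(a,bb')=\psi(a,b)+\psi(a,b')$. Dividing $\varphi(a^m,b^l)=m\varphi(a,b^l)+O(m)$ by $l$ gives $\psi(a^m,b)=m\psi(a,b)$. Then
\[
m\psi(a,b)=\psi(a,b^m)=\psi(b^m,a)+O(1)=m\psi(b,a)+O(1),
\]
so $\psi$ is symmetric. We show that $\psi=0$.

Give the variables positive real weights which are linearly independent over $\mathbb Q$. Every nonzero Laurent polynomial then has a degree and a leading coefficient $\lc$. We extend both to the field of fractions.

\textit{Step 2: $\psi(a,b)=0$ if $\lc(a)=\pm1$.} Replacing $a$ by $a^2$, we may assume that $\lc(a)=1$. The case $a=1$ is clear. Otherwise choose positive integers $N_i$ nearly proportional to the weights, and substitute $x_i\mapsto x_i+T^{N_i}$. We obtain a unimodular pair $(\tilde a,\tilde b)$ over $R[T]$, with $\tilde a$ monic of some degree $e\geq1$. At $T=0$ it equals $(a,b)$.

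Let $\tilde b_l$ be the remainder of $\tilde b^{\,l}$ modulo $\tilde a$. The row $(\tilde a,\tilde b_l)$ can be completed to a matrix in $SL_2(R[T])$ in which all entries except $\tilde a$ have degree less than $e$. All matrices of this shape are specializations of one matrix in $SL_2(C_e[T])$, where $C_e$ is the universal ring generated by the coefficients. By (c), they are products of a number of elementary matrices which depends only on $e$. Setting $T=0$, we see that $\varphi(a,b^l)$ is bounded in $l$. Hence $\psi(a,b)=0$.

\textit{Step 3: the general case.} Elementary operations over $\Z$ reduce us to a pair whose constant terms are both $1$. Add a variable $x_0$, and pull $\varphi$ back along $x_0\mapsto0$. Steps 1 and 2 apply to $R'=R[x_0]$. Put $Y=1+x_0x_1\cdots x_k$, and substitute $x_i\mapsto Yx_i$ in $a$ and $b$. This does not change the pair at $x_0=0$, so it does not change $\psi(a,b)$. Thus it suffices to treat unimodular pairs over $R'$ with $a\equiv b\equiv1\pmod Y$. We use induction on $|\lc(b)|$. If $|\lc(b)|=1$, Step 2 applies.

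Let $|\lc(b)|>1$. Divide $a$ by $b$ among Laurent polynomials, cancelling the leading term of the remainder as long as its coefficient is divisible by $\lc(b)$. The exponents which occur lie in finitely many translates of a monoid generated by finitely many exponents of negative degree. So if we are never obstructed, the remainders $a'$ vanish or their degrees tend to $-\infty$. From $ua+vb=1$ we then get $v'b=1-ua'$ with $v'$ a Laurent polynomial and $\deg(ua')<0$. This forces $\lc(b)=\pm1$, which is excluded.

The division is therefore obstructed, and one more step gives a Laurent polynomial $r$ with
\[
0<|\lc(a+rb)|<|\lc(b)|.
\]
The sums $\sum_{i=1}^lY^{-i}$ approximate $(x_0\cdots x_k)^{-1}=(Y-1)^{-1}$ with errors whose degrees tend to $-\infty$. So we may take $r\in R'[1/Y]$ instead. For large $j$, the element
\[
a''=Y^j(a+rb)+b
\]
lies in $R'$, is congruent to $1$ modulo $Y$, and has leading coefficient $\lc(a+rb)$. It is congruent to $Y^ja$ modulo $b$, and $\psi(Y,b)=\psi(Y,1)=0$. Hence $(b,a'')$ is unimodular and $\psi(a,b)=\psi(b,a'')$. This vanishes by induction.
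\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\upshape(ii)}]
Property $\FFB$ passes to quotient groups, so we may assume that $R=\Z[x_1,\ldots,x_k]$. By part (i), a quasi-cocycle is at bounded distance from a map $b_0\colon\Gamma\to B^{\rho(\Gamma)}$. This map is a quasi-homomorphism. By Proposition~\ref{prop:qm}, every continuous real linear functional is bounded on $b_0(\Gamma)$. The uniform boundedness principle shows that $b_0$ is bounded.
\end{proof}

\section{\textbf{Application to bounded cohomology}}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:bdd}]
A class in the kernel of the comparison map is represented by the coboundary of a quasi-cocycle $b\colon\Gamma_0\to B$. It vanishes if $b$ is bounded. Put $\Gamma=EL_n(R)$, and choose a section $\sigma\colon\Gamma/\Gamma_0\to\Gamma$ with $\sigma(\Gamma_0)=1$. The formula
\[
\tilde b(g)(x)=b\big(\sigma(x)^{-1}g\,\sigma(g^{-1}x)\big)
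\]
defines a quasi-cocycle for the induced representation on $\ell^2(\Gamma/\Gamma_0;B)$. This space has nontrivial type, and it has a nonzero invariant vector only if $B$ does. So $\tilde b$ is bounded by Theorem~\ref{thm:main}. Taking $g\in\Gamma_0$ and $x=\Gamma_0$ shows that $b$ is bounded.
\end{proof}

\begin{thebibliography}{BFGM}

\bibitem[BFGM]{BFGM} U. Bader, A. Furman, T. Gelander and N. Monod, \textit{Property (T) and rigidity for actions on Banach spaces}, Acta Math. \textbf{198} (2007), 57--105.

\bibitem[EJ]{EJ} M. Ershov and A. Jaikin-Zapirain, \textit{Property (T) for noncommutative universal lattices}, Invent. Math. \textbf{179} (2010), 303--347.

\bibitem[GM]{GM} I. Z. Golubchik and A. V. Mikhalev, \textit{Elementary subgroup of a unitary group over a PI-ring}, Vestnik Moskov. Univ. Ser. 1 Mat. Mekh. (1985), no. 1, 30--36.

\bibitem[Kal]{vdK} W. van der Kallen, \textit{Injective stability for $K_2$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{9} (1976), 503--515.

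\bibitem[LMS]{LMS} T. de Laat, M. Mimura and M. de la Salle, \textit{On strong property (T) and fixed point properties for Lie groups}, Ann. Inst. Fourier \textbf{66} (2016), 1859--1893.

\bibitem[Laf]{Laf} V. Lafforgue, \textit{Propri\'et\'e (T) renforc\'ee banachique et transformation de Fourier rapide}, J. Topol. Anal. \textbf{1} (2009), 191--206.

\bibitem[Lam]{Lam} T. Y. Lam, \textit{Serre's problem on projective modules}, Springer, 2006.

\bibitem[MR]{MR} J. C. McConnell and J. C. Robson, \textit{Noncommutative Noetherian rings}, Grad. Stud. Math. 30, Amer. Math. Soc., 2001.

\bibitem[Mi1]{Mim10} M. Mimura, \textit{On quasi-homomorphisms and commutators in the special linear group over a Euclidean ring}, Int. Math. Res. Not. (2010); arXiv:0911.1341.

\bibitem[Mi2]{Mim11} M. Mimura, \textit{Fixed point properties and second bounded cohomology of universal lattices on Banach spaces}, J. Reine Angew. Math. \textbf{653} (2011), 115--134; arXiv:0904.4650.

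\bibitem[Mi3]{Mim13} M. Mimura, \textit{Fixed point property for universal lattice on Schatten classes}, Proc. Amer. Math. Soc. \textbf{141} (2013); arXiv:1010.4532.

\bibitem[Mi4]{Mim15} M. Mimura, \textit{Superintrinsic synthesis in fixed point properties}, arXiv:1505.06728.

\bibitem[Mi5]{Mim18} M. Mimura, \textit{Superrigidity from Chevalley groups into acylindrically hyperbolic groups via quasi-cocycles}, J. Eur. Math. Soc. \textbf{20} (2018); arXiv:1502.03703.

\bibitem[Mon]{Mon} N. Monod, \textit{Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math. 1758, Springer, 2001.

\bibitem[Op1]{Opp1} I. Oppenheim, \textit{Banach property (T) for $SL_n(\Z)$ and its applications}, Invent. Math. \textbf{234} (2023); arXiv:2207.04407.

\bibitem[Op2]{Opp2} I. Oppenheim, \textit{Banach fixed point property for Steinberg groups over commutative rings}, arXiv:2307.11064.

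\bibitem[Oza]{Oz} N. Ozawa, \textit{Quasi-homomorphism rigidity with non-commutative targets}, J. Reine Angew. Math. \textbf{655} (2011), 89--104.

\bibitem[PX]{PX} G. Pisier and Q. Xu, \textit{Random series in the real interpolation spaces between the spaces $v_p$}, Lecture Notes in Math. 1267, Springer, 1987, 185--209.

\bibitem[Shi]{Shi} A. I. Shirshov, \textit{On rings with identity relations}, Mat. Sb. \textbf{43} (1957), 277--283.

\bibitem[Sus]{Sus} A. A. Suslin, \textit{On the structure of the special linear group over polynomial rings}, Math. USSR Izv. \textbf{11} (1977), 221--238.

\bibitem[ST]{ST} A. A. Suslin and M. S. Tulenbaev, \textit{Stabilization theorem for the Milnor $K_2$-functor}, Zap. Nauchn. Sem. LOMI \textbf{64} (1976), 131--152.

\bibitem[Va1]{Vas81} L. N. Vaserstein, \textit{On the normal subgroups of $GL_n$ over a ring}, Lecture Notes in Math. 854, Springer, 1981, 456--465.

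\bibitem[Va2]{Vas06} L. N. Vaserstein, \textit{Bounded reduction of invertible matrices over polynomial rings by addition operations}, preprint, 2006.

\bibitem[Yao]{Yao} J. Yao, \textit{Strong Banach property $(T)$ for $SL_3(\mathbb R)$}, arXiv:2611.30842.

\end{thebibliography}

\end{document}
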